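# Torsion in the fundamental group of a subset of ℝ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Peano continuum in ℝ³ whose fundamental group and first singular homology group both contain an element of order two. It is the union of the graphs of two continuous functions on a disc. This answers the question whether subsets of 3-space can have such torsion, and it disproves a conjecture of Conner, Herfort, Kent and Pavešić.

## 1. Introduction

Can the fundamental group, or the first singular homology group, of a subset of ℝ³ contain a nontrivial element of finite order? This is a well-known problem; see, for example, [2]. To my knowledge no example was known. The best previous results are the following.

- For connected open subsets of ℝ³, $H_1$ is torsion-free by Alexander duality. The group $\pi_1$ is torsion-free by a theorem of Papakyriakopoulos [11], which settled a conjecture of Hopf. Both statements pass to neighbourhood retracts, such as compact polyhedra.
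- Fundamental groups are torsion-free for one-dimensional separable metric spaces (Curtis–Fort [5]) and for arbitrary planar sets (Fischer–Zastrow [7]).
- Put $P=\mathbb Z^{\mathbb N}/\bigoplus_{\mathbb N}\mathbb Z$, a torsion-free group. Eda [6] proved that $H_1$ of a one-dimensional Peano continuum is free abelian of finite rank or isomorphic to $\mathbb Z^{\mathbb N}\oplus P$.
- In 2026, Conner, Herfort, Kent and Pavešić [4] proved that every Peano continuum $X\subset\mathbb R^3$ has $H_1(X)\cong\mathbb Z^\lambda\oplus K$, where $\lambda$ is countable and the shape kernel $K$ is a cotorsion group. They conjectured that $K$ is always $0$ or $P$ [4, Conjecture 3]; Conner had posed this in 2017 [3]. The conjecture implies that $H_1(X)$ is torsion-free.

We show that torsion does occur. Write $\mathbb R^3=\mathbb C\times\mathbb R$ and $\mathbb D=\{z\in\mathbb C:|z|\le2\}$. Homology is always singular homology.

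**Theorem 1.** *There are a continuous function $u:\mathbb D\to[0,\infty)$ and a loop $\gamma$ in*
$$Y=\{(z,0):z\in\mathbb D\}\ \cup\ \{(z,u(z)):z\in\mathbb D\}$$
*such that*

*(a) $[\gamma]^2=1$ in $\pi_1(Y)$;*

*(b) $\gamma$ represents a nonzero class in $H_1(Y;\mathbb Z/2)$.*

**Corollary 2.**

*(i) The space $Y$ is a Peano continuum in ℝ³. The group $\pi_1(Y)$ retracts onto a subgroup of order two, and $\mathbb Z/2$ is a direct summand of $H_1(Y;\mathbb Z)$. In particular, the conjecture of [3, 4] is false.*

*(ii) There is a bounded subset $\Lambda$ of a plane in ℝ³, homeomorphic to ℝ, such that $\pi_1(\mathbb R^3\setminus\Lambda)$ and $H_1(\mathbb R^3\setminus\Lambda;\mathbb Z)$ have elements of order two.*

### The idea and its sources

Kędra, Libman and Nie [8], building on Nie [10], found 2-torsion in asymptotic cones of free groups with bi-invariant metrics. By iterated substitution they build words whose squares are much easier to cancel than the words themselves. Their upper bound comes from the factorization $x_0^2=(x_0x_1)(x_1^{-1}x_0)$. Their lower bound comes from analysing non-crossing pairings of letters. In the limit, the square becomes trivial and the word does not. Nie's construction was inspired by a highly twisted curve in the projective plane, and there is an earlier analogue for commutator length due to Kharlampovich and Myasnikov [9].

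We use this idea with a different limit: an infinite word, realized as an infinite concatenation of shrinking loops. The factorization becomes
$$(w_1w_2w_3)^2=(w_1w_2)(w_3w_1)(w_2w_3).$$
The twisted curve becomes a leaf of the Arnoux–Yoccoz foliation [1] of the projective plane. The graph of $u$ is a thin tunnel that winds back and forth towards $\partial\mathbb D$, like a Waraszkiewicz spiral [12]. Sliding loops along the tunnel cancels each of the three factors. A surface bounded by $w_1w_2w_3$ itself would induce a pairing of the letters, and we show that no such pairing exists.

The proof uses no results from these papers. It needs only elementary surface topology.

## 2. Three reflections of a circle

Let $\alpha=0.5436\ldots$ be the real root of $\alpha+\alpha^2+\alpha^3=1$. Put $a=\alpha$, $b=\alpha^2$, $c=\alpha^3$. Then
$$a+b+c=1,\qquad \alpha a=b,\qquad \alpha b=c,\qquad \alpha c=a-b-c.$$

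Three points $p_1,p_2,p_3$ cut the circle $\Gamma=\mathbb R/\mathbb Z$ into open arcs $E_1,E_2,E_3$, as in the table. Let $I_i=\Gamma\setminus\overline{E_i}$, so that $p_i\in I_i$. Let $m_i$ be the midpoint of $I_i$, and let $r_i$ be the reflection of $\Gamma$ that reverses $I_i$.

| $i$ | $E_i$ | $I_i$ | $p_i$ | $m_i$ | $r_i(x)$ | $A_i$ | $B_i$ |
|---|---|---|---|---|---|---|---|
| 1 | $(0,a)$ | $(a,1)$ | $a+b$ | $(1+a)/2$ | $1+a-x$ | $(a,a+c)$ | $(a+c,m_1)$ |
| 2 | $(a,a+b)$ | $(-c,a)$ | $0$ | $(a-c)/2$ | $a-c-x$ | $(-c,0)$ | $(0,m_2)$ |
| 3 | $(a+b,1)$ | $(0,a+b)$ | $a$ | $(a+b)/2$ | $a+b-x$ | $(0,b)$ | $(b,m_3)$ |

Define a graph $G$ with vertex set $\Gamma$. For each pair $\{x,r_ix\}\subset I_i\setminus\{m_i\}$ there is one edge of *type* $i$, oriented from the first half of $I_i$ to the second half. The six vertices $p_i,m_i$ have degree one. Every other vertex has two edges, of different types.

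An edge of type $i$ has *label* $A_i$ or $B_i$ if its initial vertex lies in that interval of the table. Only the three edges at $p_1,p_2,p_3$ are unlabelled. A path of labelled edges reads a word in the letters $A_i^{\pm1},B_i^{\pm1}$.

The *height* of a path is the number of edges it traverses forwards minus the number it traverses backwards. The height of a word is its exponent sum.

### Self-similarity

Define $\sigma:\Gamma\to\Gamma$ by
$$\sigma(x)=\alpha(a-x)\quad(a-1<x<a),\qquad \sigma(a)=a+b.$$
It maps $\Gamma\setminus\{a\}$ onto $(0,a)$ by a similarity of ratio $\alpha$. Let $\theta$ be the substitution
$$A_1,B_1\mapsto B_3^{-1},\qquad A_2,B_2\mapsto B_2^{-1},\qquad A_3\mapsto A_3A_1A_2,\qquad B_3\mapsto A_3B_1A_3^{-1}.$$

**Lemma 3.** *The map $\sigma$ extends to an embedding $\Theta$ of the 1-complex $G$ into itself, with these properties.*

- *Edges of types 1 and 2 go to single edges, of types 3 and 2 respectively. Edges of type 3 go to paths of length two or three.*
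- *An edge labelled $X$ goes to a path reading $\theta(X)$.*
- *The image omits exactly the degree-one vertices $0,a,m_1$ and their edges.*

*Proof.* The map $\sigma$ takes $I_1=(a-1,0)$ onto $(b,a)$ and $I_2$ onto $(0,a-c)$, reversing orientation. These intervals are centred at $m_3$ and $m_2$. So $\sigma$ takes the edges of type 1 bijectively to the edges labelled $B_3$, and the edges of type 2 bijectively to those labelled $B_2$. In both cases it reverses orientation.

The map $\mu(x)=a+\alpha x$ takes $I_3=(0,a+b)$ onto $I_1=(a,1)$. So it takes the edges of type 3 bijectively to those of type 1, preserving orientation. It turns the labels $A_3,B_3$ into $A_1,B_1$. Direct substitution gives
$$\sigma(x)=r_3\mu(x)\quad(0<x<a),\qquad \sigma(a)=\mu(a),\qquad \sigma(x)=r_2\mu(x)\quad(a<x<a+b).$$
In the first case an edge labelled $A_3$ leads from $\sigma x$ to $\mu x$. In the third case an edge labelled $A_2$ leads from $\mu x$ to $\sigma x$. Each edge with one of these two labels arises from exactly one $x$.

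Send an edge $x\to y$ of type 3 to the path through $\sigma x,\mu x,\mu y,\sigma y$, omitting the repeated vertex when $y=a$. The edges of $G$ that remain unused are $\{0,a-c\}$, $\{b,a\}$ and $\{\sigma m_3,\mu m_3\}$, where $\mu m_3=m_1$. All the assertions follow. ∎

**Lemma 4.** *Every component of $G$ is infinite. Thus $G$ consists of bi-infinite lines and six rays, which start at the points $p_i,m_i$.*

*Proof.* By Lemma 3, every component $K$ contains $\Theta(K')$ for some component $K'$. Suppose that $K_0$ is a finite component with the least possible number of edges. Choose components $K_j$ with $\Theta(K_{j+1})\subset K_j$.

By minimality, all $K_j$ have the same number of edges. Hence $K_j$ has no edge of type 3 for $j\ge1$, and therefore no edge of type 1 for $j\ge2$. So for $j\ge2$ the component $K_j$ is a single edge of type 2. The distance in $I_2$ between its endpoints is multiplied by $\alpha^{-1}$ whenever $j$ increases by one. This is impossible. ∎

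### Heights along a leaf

Call a point of $\Gamma$ *generic* if it is not in $\mathbb Q(\alpha)/\mathbb Z$. The generic points span a union $G^*$ of components of $G$. These components are lines, which we call *leaves*.

By Lemma 3, $\Theta$ restricts to a homeomorphism of $G^*$. So for each $k\ge0$, every leaf is a concatenation of *$k$-tiles* $\Theta^k(e)$, where $e$ runs through the edges of some leaf. The *label* of the tile is the label $X$ of $e$. The tile reads $\theta^k(X)$ and has at most $3^k$ edges.

A set is *$\varepsilon$-dense* if every point of $\Gamma$ is at distance at most $\varepsilon$ from one of its points.

**Lemma 5.**

*(a) Every subpath of two consecutive $k$-tiles has height at most $12k+2$ in absolute value.*

*(b) Two consecutive $(k+5)$-tiles contain a $k$-tile of every label, and their vertices are $\alpha^k$-dense.*

*(c) The word $\theta^{4j}(A_3)$ has height $1$ and has a prefix of height $j$.*

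*Proof.* (a) Let $\xi_1,\xi_2,\xi_3,\xi_4$ be the heights of $\theta^k(A_1),\theta^k(A_2),\theta^k(A_3),\theta^k(B_3)$. The words $\theta^k(B_1),\theta^k(B_2)$ also have heights $\xi_1,\xi_2$. Increasing $k$ by one replaces this vector by $(-\xi_4,-\xi_2,\xi_1+\xi_2+\xi_3,\xi_1)$. Starting from $k=0$ we get
$$(1,1,1,1)\to(-1,-1,3,1)\to(-1,1,1,-1)\to(1,-1,1,-1)\to(1,1,1,1).$$
So $\theta^4$ preserves heights, and every tile has height at most 3 in absolute value.

A $(k+1)$-tile consists of at most three $k$-tiles. By induction, a subpath of a $k$-tile that starts at either end has height at most $6k+1$ in absolute value. Measuring from the common vertex of the two tiles gives (a).

(b) The word
$$\theta^3(A_3)=(A_3A_1A_2B_3^{-1}B_2^{-1})\,A_3B_1^{-1}A_3^{-1}B_2\tag{1}$$
contains all six letters. If $X$ has subscript 1 or 3, then $\theta^2(X)$ contains $A_3^{\pm1}$, so $\theta^5(X)$ contains all six letters. Of two consecutive edges, at least one has type 1 or 3. This proves the first claim.

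The initial vertices of all $k$-tiles lie in $\sigma^k(\Gamma\setminus\{a\})$, an arc of length $\alpha^k$. Two $k$-tiles with the same label are traced out by the same sequence of reflections. So their corresponding vertices are within $\alpha^k$ of each other. Every generic point is a vertex of some $k$-tile, and the second claim follows.

(c) Let $Q$ be the bracketed word in (1). It has height 1. The word $\theta^4(A_3)$ begins with $\theta^3(A_3)$, hence with $QA_3$. By induction, $\theta^{4j}(A_3)$ begins with $\theta^{4(j-1)}(Q)\cdots\theta^4(Q)\,Q\,A_3$. Since $\theta^4$ preserves heights, (c) follows. ∎

Fix a leaf, with successive vertices $x_n$, $n\in\mathbb Z$. Let $h(n)$ be the height of the path from $x_0$ to $x_n$. Extend $h$ to ℝ by linear interpolation.

Call an integer $n$ a *$d$-valley* if there are integers $1\le n'<n<n''$ with
$$h\ge h(n)-d\ \text{ on }[n',n''],\qquad h(n'),\,h(n'')\ge h(n)+d+1.$$
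Call $n$ a *$d$-peak* if the same holds for $-h$.

**Proposition 6.**

*(a) For every $N$, the set $\{x_n:n\ge N\}$ is dense in $\Gamma$.*

*(b) For every $M$, the oscillation of $h$ exceeds $M$ on every sufficiently long interval.*

*(c) Let $k\ge0$, $d=12k+62$ and $N\ge1$. The points $x_n$ for which $n\ge N$ is a $d$-valley are $\alpha^k$-dense. The same holds for $d$-peaks.*

*Proof.* Every sufficiently long segment of the leaf contains two consecutive $(k+5)$-tiles. So (a) and (b) follow from Lemma 5(b) and (c).

For (c), apply Lemma 5(b) and (c) with $j=2d+2$. There are infinitely many disjoint intervals in $[N,\infty)$ on which the maximum of $h$ exceeds both end values by at least $2d+1$. The interval between maximum points of two of them is an interval $[n',n'']$ on which the minimum $h(n_0)$ is at least $2d+1$ below both end values.

Take two consecutive $(k+5)$-tiles whose union contains $x_{n_0}$. By Lemma 5(a), all their vertices $x_n$ satisfy $h(n)\le h(n_0)+d$. So their indices lie in $(n',n'')$ and are $d$-valleys. By Lemma 5(b), these vertices are $\alpha^k$-dense. For peaks, argue in the same way at the maximum of one of the original intervals. ∎

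### Pairings by reflections

An *itinerary* is a finite sequence $\mathbf i=i_1\dots i_l$ in $\{1,2,3\}$ with no two consecutive terms equal. Put $r_{\mathbf i}=r_{i_l}\cdots r_{i_1}$. Let $D(\mathbf i)\subset\Gamma$ be the closure of the set of generic points at which a path with successive edge types $\mathbf i$ starts.

**Lemma 7.**

*(a) Suppose that $x\in D(\mathbf i)\cap D(\mathbf j)$, that $r_{\mathbf i}x=r_{\mathbf j}x$, and that the lengths of $\mathbf i$ and $\mathbf j$ have the same parity. Then $\mathbf i=\mathbf j$.*

*(b) Suppose that $\mathbf i$ is nonempty, $x\in D(\mathbf i)$ and $r_{\mathbf i}x=x$. Then every path with itinerary $\mathbf i$ that starts at a generic point sufficiently close to $x$ has height $\pm1$.*

*Proof.* Enlarge $G$ by adding, for each $i$, a loop of type $i$ at $m_i$ and an edge of type $i$ joining the endpoints of $I_i$. By Lemma 4, the components of the enlarged graph are:

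- lines;
- three rays, each with a loop at its initial vertex;
- one triangle $p_1p_2p_3$ with a ray attached at each vertex.

If $x\in D(\mathbf i)$, the points $r_{i_t}\cdots r_{i_1}x$ form a walk in this graph, with edge types $\mathbf i$. The walk never uses the same edge twice in succession.

It also never uses two sides of the triangle in succession. Indeed, the sides at $p_i$ have types $j,k$, where $\{i,j,k\}=\{1,2,3\}$. A generic vertex with edges of these two types lies in $E_i$, and $p_i\notin\overline{E_i}$.

Once the walk moves outwards along a ray, it continues outwards. Hence it uses at most one added edge, and there are two possibilities:

1. The walk is the unique shortest path between its endpoints.
2. The walk runs down a ray to some $m_i$, around the loop, and up the same ray.

For given endpoints there is at most one walk of each kind, and the two lengths have opposite parity. This proves (a).

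In (b) the walk is of the second kind, and it retraces its edges after the loop. The orientation of an edge $\{y,r_jy\}$ is locally constant for $y\in I_j\setminus\{m_j\}$. So along a nearby generic path, the contributions to the height cancel in pairs, except for that of the middle edge. ∎

**Lemma 8.** *There is no finite family of disjoint open arcs $J_1,J_1',\dots,J_q,J_q'$, with closures covering $\Gamma$, together with itineraries $\mathbf i_\nu$ such that $J_\nu\subset D(\mathbf i_\nu)$ and $r_{\mathbf i_\nu}J_\nu=J'_\nu$.*

*Proof.* Suppose there is such a family. For $\mathbf i_\nu=i_1\dots i_l$, put $J_\nu^t=r_{i_t}\cdots r_{i_1}J_\nu$. Both $J_\nu^{t-1}$ and $J_\nu^t$ lie in $\overline{I_{i_t}}$. Define step functions $g_i:\Gamma\to\mathbb Z/2$ by
$$g_i=\sum_\nu\ \sum_{t:\ i_t=i}\big(1_{J_\nu^{t-1}}+1_{J_\nu^t}\big).$$
Then $g_i$ vanishes on $E_i$, and $g_i\circ r_i=g_i$. By telescoping, $g_1+g_2+g_3=1$ outside a finite set.

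Mark the edge $\{x,r_ix\}$ if the one-sided limits of $g_i$ differ at $x$, or equivalently at $r_ix$. Only finitely many edges are marked.

A vertex of degree two lies in some $E_k$, where $g_i+g_j=1$ outside a finite set. So either both of its edges are marked or neither is. The marked edges therefore form a union of components. By Lemma 4, no edge is marked.

By symmetry, $g_i$ has no jump at $m_i$ either. So $g_i$ equals a constant $\varepsilon_i$ on $I_i$, outside a finite set. We obtain
$$\varepsilon_1+\varepsilon_2=\varepsilon_2+\varepsilon_3=\varepsilon_3+\varepsilon_1=1.$$
Adding these equations gives $0=1$ in $\mathbb Z/2$. ∎

## 3. The space, the loop, and the proof of Theorem 1(a)

For $s\in\mathbb R$ and $-1\le v\le1$, put
$$\rho(s)=2-\frac1{1+|s|},\qquad \delta(s)=\frac{\max(s,0)}{10(1+s^2)},\qquad \zeta(s,v)=\rho(s)\,e^{2\pi\mathrm i\,(h(s)+v\delta(s))}.$$
Note that $0\le\delta\le1/20$. The map $\zeta$ takes $(0,\infty)\times(-1,1)$ homeomorphically onto an open set $U\subset\{1<|z|<2\}$.

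Define $u(\zeta(s,v))=\delta(s)(1-|v|)$ on $U$, and $u=0$ on the rest of ℂ. This function is continuous, because $\delta(s)\to0$ both as $s\to0$ and as $s\to\infty$. It defines the space $Y$ of Theorem 1.

Let $\beta(t)=(2e^{2\pi\mathrm it},0)$, and take $o=\beta(0)$ as base point. The loop $\beta|_{[0,1]}$ is null-homotopic in the flat disc $\mathbb D\times\{0\}$.

For $s\in\mathbb R$, let $\lambda_s$ be the loop in $Y$ based at $\beta(h(s))$ that consists of five pieces of equal duration:

1. the radial segment in the flat disc to $(\zeta(s,0),0)$;
2. the path $(\zeta(s,v),0)$, with $v$ going from $0$ to $-1$;
3. the path $(\zeta(s,v),\delta(s)(1-|v|))$, with $v$ going from $-1$ to $1$;
4. the path $(\zeta(s,v),0)$, with $v$ going from $1$ to $0$;
5. the radial segment back to $\beta(h(s))$.

These loops depend continuously on $s$, and their diameters tend to zero as $|s|\to\infty$. For integers $n$, the loop $\lambda_n$ is based at $o$.

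Insert into $\Gamma$ an interval $P_n$ of length $2^{-|n|}$ at each point $x_n$. This gives a circle $C$ and a monotone map $\kappa:C\to\Gamma$ that collapses each $P_n$ to $x_n$. Define $\gamma:C\to Y$ as follows:

- on $P_n$ it traverses $\lambda_n$, forwards if $n$ is even and backwards if $n$ is odd;
- elsewhere it equals $o$.

The map $\gamma$ is continuous, being the uniform limit of the maps that use only the loops with $|n|\le N$.

**Proof of Theorem 1(a).** For an arc $J\subset\Gamma$ with non-generic endpoints, let $w(J)\in\pi_1(Y,o)$ be the class of $\gamma$ restricted to $\kappa^{-1}(\overline J)$. We claim that $w(I_i)=1$.

Let $J,J'$ be the first and second halves of $I_i$. For $x_n\in J$, let $n'=n\pm1$ be the index with $x_{n'}=r_ix_n$. The edge from $x_n$ to $x_{n'}$ points forwards, so
$$h(n+t(n'-n))=h(n)+t\qquad(0\le t\le1).$$
Thus all the loops $\lambda_{n+t(n'-n)}$ with $x_n\in J$ have the same base point $\beta(t)$.

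Define $H_t:\kappa^{-1}(\overline J)\to Y$ to traverse $\lambda_{n+t(n'-n)}$ on $P_n$, in the direction given by the parity of $n$, and to equal $\beta(t)$ elsewhere. This homotopy is continuous, again as a uniform limit.

The loop $H_0$ represents $w(J)$. The reflection $r_i$ reverses the order of the points, and $n'$ has parity opposite to $n$. So $H_1$ is a reparametrization of the reverse of $\gamma|_{\kappa^{-1}(\overline{J'})}$. During the homotopy the base point traverses the null-homotopic loop $\beta$. Hence $w(J)=w(J')^{-1}$, and $w(I_i)=w(J)w(J')=1$.

Put $w_i=w(E_i)$. We have shown that $w_1w_2=w_2w_3=w_3w_1=1$. Therefore
$$[\gamma]^2=(w_1w_2w_3)^2=(w_1w_2)(w_3w_1)(w_2w_3)=1.\qquad∎$$

## 4. Proof of Theorem 1(b)

We use the following count twice.

**Lemma 9.** *Cut a compact connected surface $F$ along $q\ge1$ disjoint properly embedded arcs. Call the $2q$ resulting copies of the arcs "sides". Let $e_j$ be the number of pieces that are discs with exactly $j$ sides. Then*
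$$q\le-3\chi(F)+2e_1+e_2.$$

*Proof.* The Euler characteristics of the pieces add up to $\chi(F)+q$. Every piece has a side, and a piece that is not a disc has $\chi\le0$. Hence $\chi(F)+q\le e_1+e_2+(2q-e_1-2e_2)/3$. ∎

Suppose that $\gamma$ is zero in $H_1(Y;\mathbb Z/2)$. Then $[\gamma]$ is a product of squares in $\pi_1(Y,o)$. So there are a compact connected surface $S$, possibly non-orientable, with $\partial S=C$, and a continuous map $f:S\to Y$ extending $\gamma$. We shall construct the family that Lemma 8 forbids.

### Step 1. Disjoint curves issuing from the letters

Let $V=\{(z,t)\in Y:t>0\}$ be the roof of the tunnel. It is open in $Y$ and has coordinates $(s,v)\in(0,\infty)\times(-1,1)$. We regard $s$ and $v$ as functions on the open set $W=f^{-1}(V)\subset S$.

The set $W\cap C$ consists of the open middle fifths of the intervals $P_n$ with $n\ge1$. On the $n$-th of these, $s=n$ and $v$ is a homeomorphism onto $(-1,1)$.

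Choose a locally finite triangulation of $W$ so fine that $v$ has oscillation less than $1/2$ on each triangle. Colour the vertices according to whether $v\ge0$ or $v<0$. In each triangle that has both colours, join the midpoints of its two bicoloured edges.

The result is a 1-manifold $L$, closed in $W$, on which $|v|\le1/2$. Its boundary is $L\cap C$ and consists of exactly one point $y_n\in P_n$ for each $n\ge1$. Let $L_n$ be the component of $L$ containing $y_n$.

The function $s:L\to(0,\infty)$ is proper. Indeed, for $0<s_0\le s_1$, the set $\{s_0\le s\le s_1,\ |v|\le1/2\}\subset V$ is compact, so its preimage under $f$ is a compact subset of $W$.

In particular, only finitely many components of $L$ meet $\{s=1\}$. Call $n$, and also $x_n$, *good* if $n\ge1$ and $L_n$ does not meet $\{s=1\}$. All large $n$ are good, so the good points are dense by Proposition 6(a). For good $n$, one of the following holds:

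- $L_n$ is a compact arc from $y_n$ to $y_{n^*}$, where $n^*\ne n$ is good. We call it a *good arc*.
- $L_n$ is a ray, on which $s$ is unbounded above.

Choose a compact connected smooth subsurface $\Sigma\subset S$ that contains $C$ and all the $L_n$, and misses $f^{-1}(0,0)$. To obtain one, take a smooth function equal to 1 on $f^{-1}\{|z|\ge1\}$ and to 0 on $f^{-1}(0,0)$. Then take the component containing $C$ of the superlevel set of a regular value in $(0,1)$.

Also remove a small open disc whose closure lies in the interior of $\Sigma$ and misses $L$. Then $\Sigma$ has a boundary circle other than $C$, and the curves $L_n$ meet $\partial\Sigma$ only in $C$.

The argument of the first coordinate of $f$, divided by $2\pi$, is a continuous map $\omega:\Sigma\to\mathbb R/\mathbb Z$. By construction,
$$\omega\text{ is within }\tfrac1{20}\text{ of }0\text{ on }C,\qquad \omega\equiv h(s)+v\delta(s)\pmod 1\ \text{ on each }L_n.\tag{2}$$

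### Step 2. Bounded displacement inside a disc

*Let $R\subset\Sigma$ be a closed disc bounded by one or two good arcs and by segments of $C$. Then there is $M$ such that, for every good $n$ with $y_n\in R$, the curve $L_n$ is a good arc in $R$ and $|n^*-n|\le M$.*

Distinct components of $L$ are disjoint, so $L_n\subset R$. The map $\omega$ has a continuous real lift on $R$, and this lift is bounded. By (2), the oscillation of $h(s)$ on $L_n$ is bounded independently of $n$. By Proposition 6(b), so is the length of the interval $s(L_n)$. This excludes rays and bounds $|n^*-n|$.

### Step 3. No good arc cuts off a disc

Suppose that a good arc and a segment $T\subset C$ bound a disc $R\subset\Sigma$. By Step 2, all good points in the interior of the arc $\kappa(T)$ are paired by $x_n\leftrightarrow x_{n^*}$, with $|n^*-n|$ bounded.

A real lift of $\omega$ on $R$ has oscillation at most $1/10$ on $T$. So (2) gives $|h(n^*)-h(n)|\le1/5$. These heights are integers, hence
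$$h(n^*)=h(n).\tag{3}$$

The pairing is non-crossing, because it is realized by disjoint arcs in a disc. Consider the subarc of $\kappa(T)$ spanned by a pair, and choose a good point in its middle third. Its partner lies in the same subarc. So the new pair spans a subarc at most $2/3$ as long. Thus there are pairs spanning arbitrarily short subarcs.

For these pairs, the paths in the leaf from $x_n$ to $x_{n^*}$ have bounded length. Passing to a subsequence, we may assume that they have the same nonempty itinerary $\mathbf i$, and that $x_n$ and $x_{n^*}$ converge to one point $x$. Then $x\in D(\mathbf i)$ and $r_{\mathbf i}x=x$. Lemma 7(b) now contradicts (3).

### Step 4. Finitely many families of good arcs

Call two good arcs *parallel* if they are equal, or if they are opposite sides of a rectangle in $\Sigma$ whose other two sides lie in $C$. This rectangle is unique, since $\Sigma$ has a boundary circle other than $C$.

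By Step 3, any further good arc in a rectangle joins its two sides in $C$ and splits it into two rectangles. Two rectangles sharing a good arc as a side are either nested or fit together to form a rectangle. So parallelism is an equivalence relation. Moreover, any finite set of at least two parallel arcs lies in the rectangle of two of them.

Apply Lemma 9 to finitely many pairwise non-parallel good arcs. We have $e_1=0$ by Step 3. We also have $e_2=0$: a disc with two sides from different arcs would be a rectangle, and a disc with two sides from the same arc would make up all of $\Sigma$, leaving no other boundary circle. Hence there are only finitely many parallelism classes.

Consider a class with more than one member. It is exhausted by a nondecreasing sequence of its rectangles $R_l$. The two sides of $R_l$ in $C$ project under $\kappa$ to disjoint closed arcs $K_l,K'_l\subset\Gamma$. We name them so that both sequences are nondecreasing. Put
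$$J=\bigcup_l\operatorname{int}K_l,\qquad J'=\bigcup_l\operatorname{int}K'_l.$$
These are disjoint open arcs. If $L_n$ belongs to the class, then $x_n\in\overline J\cup\overline{J'}$.

Conversely, by Steps 2 and 3, every good $x_n\in J\cup J'$ has $L_n$ in the class. Since good points are dense, the arcs $J,J'$ belonging to different classes are disjoint.

*Claim: there is a single itinerary $\mathbf i$ with $J\subset D(\mathbf i)$ and $r_{\mathbf i}J=J'$.*

Fix $l$. The map $x_n\mapsto x_{n^*}$ is a monotone bijection between the good points of $K_l$ and those of $K'_l$. It extends to a homeomorphism $\psi:K_l\to K'_l$.

By Step 2, only finitely many itineraries $\mathbf i$ occur for the paths from $x_n$ to $x_{n^*}$ with $x_n\in K_l$ good. Let $Z_{\mathbf i}$ be the closure of the set of those $x_n$ that use $\mathbf i$. Then $Z_{\mathbf i}\subset D(\mathbf i)$, and $\psi=r_{\mathbf i}$ on $Z_{\mathbf i}$.

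The sets $Z_{\mathbf i}$ cover $K_l$. Since they are closed, the infinite ones already cover it. If $Z_{\mathbf i}$ is infinite, compare $\psi$ and $r_{\mathbf i}$ near an accumulation point: either both preserve orientation or both reverse it. So the itineraries with infinite $Z_{\mathbf i}$ all have lengths of the same parity.

By Lemma 7(a), the infinite sets $Z_{\mathbf i}$ are pairwise disjoint. Since $K_l$ is connected, there is only one. Thus $K_l\subset D(\mathbf i)$ and $\psi=r_{\mathbf i}$ on $K_l$. By Lemma 7(a) again, $\mathbf i$ does not depend on $l$. This proves the claim.

### Step 5. Rays cannot fill an interval

*There is no nonempty open arc $K\subset\Gamma$ such that $L_n$ is a ray for every good $x_n\in K$.*

Suppose that $K$ is such an arc. Let $k$ be large and put $d=12k+62$. Choose an even number $q\ge c_K\alpha^{-k}$ of disjoint closed subarcs of $K$ of length $2\alpha^k$, where $c_K>0$ depends only on $K$. By Proposition 6(c), we can choose good points $x_{n_1},\dots,x_{n_q}$ in successive subarcs whose indices are alternately $d$-valleys and $d$-peaks. We show that $q=O(d)$, which is a contradiction for large $k$.

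Fix a smooth map $\phi:\Sigma\to\mathbb R/\mathbb Z$, independent of $k$, that is within $1/20$ of $\omega$. Choose it so that $1/2$ is a regular value of both $\phi$ and $\phi|_{\partial\Sigma}$. Put
$$F_d=\{(y,t)\in\Sigma\times\mathbb R:\ \phi(y)\equiv t\!\!\pmod 1,\ \ |t|\le d+\tfrac12\}.$$

This is a compact surface with corners. It consists of $2d+1$ copies of $F_0$, glued along $2d$ copies of the compact 1-manifold $\phi^{-1}(1/2)$. By Mayer–Vietoris, its first Betti number is $O(d)$. Its corners are the points over $\partial\Sigma$ with $|t|=d+\frac12$, and their number does not depend on $d$.

By (2), the circle $C$ lifts to a boundary circle $C_0$ of $F_d$ on which $|t|\le1/10$. Let $F$ be the component of $F_d$ containing $C_0$. Then $-\chi(F)\le O(d)$.

For $n=n_j$, lift the ray $L_n$ to the covering $\{(y,t):\phi(y)\equiv t\}$ of $\Sigma$, starting on $C_0$. By (2), along this lift
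$$|t-(h(s)-h(n))|\le\tfrac1{10}.$$

Suppose that $n$ is a $d$-valley, with witnesses $n'<n<n''$. Since $s$ is unbounded on $L_n$, it eventually reaches $n'$ or $n''$. Until it first does so, $t\ge-d-\frac1{10}$. At that moment, $t\ge d+\frac9{10}$. So the lift reaches the level $t=d+\frac12$ before the level $t=-d-\frac12$. For a $d$-peak the opposite holds.

Stop each lift when it first reaches one of these two levels. We obtain $q$ disjoint properly embedded arcs in $F$. They start on $C_0$ and, in cyclic order, end alternately on the top and bottom levels.

Cut $F$ along these arcs. Each arc has exactly one end on $C_0$, so $e_1=0$.

Now consider a disc piece with two sides. One of its two segments of $\partial F$ lies in $C_0$ and joins consecutive arcs. The other segment therefore runs in $\partial F$ from the top level to the bottom level, and so contains a corner. Different pieces contain different corners. Hence $e_2$ is bounded independently of $d$.

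Lemma 9 gives $q=O(d)=O(k)$. This contradicts $q\ge c_K\alpha^{-k}$.

### Step 6. Conclusion

Step 4 provides finitely many pairs $(J,J')$, with all these open arcs disjoint. Each pair has an itinerary $\mathbf i$ with $J\subset D(\mathbf i)$ and $r_{\mathbf i}J=J'$.

The closures of these arcs cover $\Gamma$. Otherwise their complement would contain an open arc $K$ that also avoids the finitely many points belonging to one-member classes. Every good point of $K$ would then have a ray, contrary to Step 5.

This family contradicts Lemma 8. Hence $\gamma$ is nonzero in $H_1(Y;\mathbb Z/2)$, and Theorem 1 is proved. ∎

## 5. Proof of Corollary 2

(i) The space $Y$ is the union of two intersecting closed discs, so it is a Peano continuum. By Theorem 1, $\gamma$ has order exactly two in $\pi_1(Y)$ and in $H_1(Y;\mathbb Z)$.

Choose a linear functional on $H_1(Y;\mathbb Z/2)$ that is nonzero on $\gamma$. It induces retractions of $\pi_1(Y)$ and $H_1(Y;\mathbb Z)$ onto the subgroups generated by $\gamma$. The groups allowed by the conjecture of [3, 4] are torsion-free, so $Y$ is a counterexample.

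(ii) Let $\Lambda=\{(\zeta(s,0),0):s>0\}$. It is homeomorphic to ℝ, since $|\zeta(s,0)|=\rho(s)$ is strictly increasing for $s>0$. The homeomorphism $(z,t)\mapsto(z,t+u(z)/2)$ of ℝ³ carries $\Lambda$ to
$$\Lambda'=\{(\zeta(s,0),\delta(s)/2):s>0\}.$$
It suffices to show that $Y$ is a retract of $\mathbb R^3\setminus\Lambda'$.

The open tunnel $\Omega=\{(z,t):0<t<u(z)\}$ is parametrized by $(\zeta(s,v),\delta(s)\tau)$, where $s>0$ and $(v,\tau)$ lies in the open triangle $0<\tau<1-|v|$. The curve $\Lambda'$ corresponds to $(v,\tau)=(0,\frac12)$.

Project each triangle radially from this point onto its boundary, and use the identity outside $\Omega$. This retracts $\mathbb R^3\setminus\Lambda'$ onto $\mathbb R^3\setminus\Omega$. The map is continuous at $|z|=1$ and $|z|=2$, because it moves points by $O(\delta(s))$.

Finally, $\mathbb R^3\setminus\Omega=\{t\le0\}\cup\{t\ge u(z)\}$ retracts vertically onto $(\mathbb C\times\{0\})\cup Y$. This set retracts onto $Y$ by radial projection of $\{|z|\ge2\}$ to $\partial\mathbb D$. ∎

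The construction produces elements of order two. It does not decide whether other finite orders occur for subsets of ℝ³.
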